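\documentclass[11pt]{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{goal}[thm]{Goal}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\one}{\mathbf 1}
\newcommand{\HB}{\mathbf H}
\newcommand{\AC}{\mathcal A}
\newcommand{\DC}{\mathcal D}
\newcommand{\FC}{\mathcal F}
\newcommand{\HC}{\mathcal H}
\newcommand{\IC}{\mathcal I}
\newcommand{\PC}{\mathcal P}
\newcommand{\VC}{\mathcal V}
\newcommand{\WC}{\mathcal W}
\newcommand{\Nt}{\widetilde{\mathcal N}}
\newcommand{\ext}{\mathrm{ext}}
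\newcommand{\fin}{\mathrm{fin}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HOM}{HOM}
\DeclareMathOperator{\END}{END}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Br}{Br}

\title{Cyclotomic Hecke categories via Gaitsgory's central sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a monoidal triangulated category whose Grothendieck ring is the Ariki--Koike algebra, the generic Hecke algebra of the complex reflection group $G(d,1,n)$. It is obtained from the affine Hecke category by adjoining $d$ morphisms out of the standard central sheaf and killing one Koszul complex. It has standard objects indexed by $G(d,1,n)$, it categorifies the canonical trace, and its Serre functor is the full twist. A variant handles $G(d,p,n)$ after extension of scalars.
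\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The Hecke category beyond Coxeter groups}

For a finite Coxeter group $W$, the homotopy category of Soergel bimodules categorifies the Hecke algebra \cite{Soe}, along with most of the structure that makes this algebra useful. Braids lift to invertible complexes \cite{Rou}. The complexes attached to the elements of $W$ form a semiorthogonal generating set, and morphisms out of the identity categorify the standard trace \cite{LW}. The full twist gives the Serre functor \cite{BBM,GHMN}.

A complex reflection group also has a braid group, a full twist and a Hecke algebra \cite{BMR}, and the latter is expected to carry a canonical trace \cite{BMM}. Whether it has a Hecke category is an open problem; see \cite{GT,LTV} for discussion. The basic test case is $G(d,1,n)=(\Z/d\Z)^n\rtimes S_n$, whose Hecke algebra $\HB_{d,n}$ is the algebra of Ariki and Koike \cite{AK}.

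\begin{goal}\label{goal}
Construct a monoidal triangulated category with Grothendieck ring $\HB_{d,n}$, keeping all parameters independent, which has the four features listed above.
\end{goal}

\subsection{Earlier work}

The obvious plan is to imitate Soergel, using the reflection representation. Gobet and Thiel \cite{GT} carried this out for cyclic groups, the case $n=1$. The resulting Grothendieck ring is too large: its rank is $d(d-1)+1$ rather than $d$. Lacabanne, Tubbenhauer and Vaz \cite{LTV} associate algebras with $G(m,m,n)$ and propose a strategy for categorifying them.

When $d=2$ the group is of type $B_n$. Soergel's theory then treats equal parameters, folding \cite{EFold} reaches some unequal ones, and Kato \cite{Kato} realizes the affine algebra with independent parameters in equivariant $K$-theory. For general $d$, the center of $\HB_{d,n}$ is related to the $K$-theory of Gieseker varieties \cite{KPS}. We know of no earlier solution to Goal \ref{goal} with $d\ge 3$ and $n\ge 2$.

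\begin{remark}
There is a large literature in which modules over $\HB_{d,n}$ categorify representations of Kac--Moody algebras. Here we are one level higher: $\HB_{d,n}$ is the thing being categorified.
\end{remark}

\subsection{The approach}

The algebra $\HB_{d,n}$ is the quotient of the extended affine Hecke algebra $\HB_\ext$ of $GL_n$ by the relation $\prod_{i=1}^d(X_1-Q_i)=0$. So one would like to take a quotient of the affine Hecke category $\HC_\ext$. The trouble is that the relation should be the class of a complex, and $\HC_\ext$ has no morphisms from which to build the differential: the powers of $X_1$ lie in different blocks.

Our way out comes from Elias's paper \cite{EGait}, which concerns level $d=1$. There the map $\HB_\ext\to\HB_{1,n}$ is called \emph{flattening}, and it is studied through Gaitsgory's central sheaf $\VC$ for the standard representation \cite{Gait}. Elias writes $\VC$ as a convolution of the Wakimoto complexes $X_1,\ldots,X_n$. He proposes that flattening turns it into the tautological bundle of Gorsky--Negu\c t--Rasmussen \cite{GNR}, and its Wakimoto filtration into a filtration by Jucys--Murphy complexes. The point we take from this is that although $X_1$ is not central, it is the first step in a filtration of a central object.

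Because $\VC$ is central, one can freely adjoin $d$ morphisms $\VC\to\one$ to $\HC_\ext$ and still have a monoidal category. Restricting them along the Wakimoto filtration gives $d$ morphisms $X_1\to\one$. Their Koszul complex $K$ categorifies the cyclotomic relation, and we kill the ideal it generates.

It remains to show that this does not kill too much. Using the rest of the Wakimoto filtration, we prove that the quotient is equivalent to an explicit full subcategory, a \emph{window}, generated by $d^n n!$ objects.

\begin{remark}
Two other ideas are borrowed. Oblomkov and Rozansky \cite{OR} use a framing vector to pass from the affine braid group to the finite one, in a category of matrix factorizations. Windows come from geometric invariant theory \cite{BFK,HL}; the version we need is proven here directly.
\end{remark}

\subsection{The main theorem}

Let $R$ be a polynomial ring on $n$ generators of degree two, and let $\HOM$ denote the sum of the morphism spaces over all shifts. Let $\Pi=(X_1\cdots X_n)^d$, the full twist of $G(d,1,n)$.

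\begin{thm}\label{thm:main}
For all $d,n\ge1$ there is a rigid monoidal triangulated category $\HC_{d,n}$, with $d+1$ grading shifts and finite-dimensional morphism spaces, and a monoidal functor $\flat_d\colon\HC_\ext\to\HC_{d,n}$, with the following properties.
\begin{enumerate}
\item The Grothendieck ring of $\HC_{d,n}$ is $\HB_{d,n}$, over $\Z[v^{\pm1},Q_1^{\pm1},\ldots,Q_d^{\pm1}]$, and $\flat_d$ induces the natural map $\HB_\ext\to\HB_{d,n}$. Braids lift to invertible objects.
\item There are invertible objects $T_w$, indexed by $w\in G(d,1,n)$, which generate $\HC_{d,n}$ under cones and shifts. One has $\END(T_w)\cong R$, and there is a partial order such that $\HOM(T_x,T_y)=0$ unless $y\preceq x$.
\item The functor $\flat_d$ is fully faithful on the finite Hecke category of $S_n$. When $d=1$ it is an equivalence from this category, once the shift $Q_1$ is adjoined.
\item For $w\ne e$ one has $\HOM(\one,T_w)=0=\HOM(T_w,\Pi)$, while $\HOM(\one,\Pi)$ is free of rank one over $R$.
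\end{enumerate}
\end{thm}

Part (4) says that $\HOM(\one,-)$ categorifies the canonical trace and that $\Pi$ gives the Serre functor, see \S\ref{ssec:duality}. Thus Goal \ref{goal} is achieved. Theorem \ref{thm:dpn} extends part (1) to $G(d,p,n)$, in a weaker form which requires a base change.

Our category is the analog of the homotopy category of Soergel bimodules. We do not claim that it is the homotopy category of an additive monoidal category, and we say nothing about the exceptional complex reflection groups.

\subsection{Structure of the paper}

In \S\ref{sec:affine} we recall the affine Hecke category. In \S\ref{sec:construction} we define $\HC_{d,n}$ and look at small cases. In \S\ref{sec:straight} we lift the Bernstein relations, and in \S\ref{sec:window} we prove the window theorem. The proof of Theorem \ref{thm:main} is completed in \S\ref{sec:standard}, and \S\ref{sec:dpn} treats $G(d,p,n)$.

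\section{The affine Hecke category}\label{sec:affine}

\subsection{Groups and algebras}

The cylindrical braid group $\Br_\ext$ has generators $T_1,\ldots,T_{n-1}$ satisfying the braid relations, and commuting generators $X_1,\ldots,X_n$, with
\begin{equation}\label{eq:braid}
T_iX_iT_i=X_{i+1},\qquad T_iX_j=X_jT_i\quad(j\ne i,i+1).
\end{equation}
For $d\ge2$ it is also the braid group of $G(d,1,n)$. The algebra $\HB_\ext$ is the quotient of its group algebra over $\Z[v^{\pm1}]$ by $(T_i-v)(T_i+v^{-1})=0$.

For $\al\in\Z^n$ write $X^\al=\prod X_j^{\al_j}$ and $|\al|=\sum\al_j$, and let $\ep_1=(1,0,\ldots,0)$. Call $\al$ \emph{increasing} if $\al_1\le\cdots\le\al_n$. Each element $w=t_\al u$ of $W_\ext=\Z^n\rtimes S_n$ has a positive lift $T_w\in\Br_\ext$. One has $T_{t_\al}=X^\al$ for increasing $\al$, and $T_{s_iw}=T_i^{\pm1}T_w$ and $T_{ws_i}=T_wT_i^{\pm1}$. The elements $X^\al T_u$, for $\al\in\Z^n$ and $u\in S_n$, form a basis of $\HB_\ext$.

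We identify $G(d,1,n)$ with the set
\begin{equation}
\Lambda_d=\{t_\al u\mid \al\in[0,d-1]^n,\ u\in S_n\}\subset W_\ext .
\end{equation}

\subsection{The coherent model}

Adjoining morphisms out of $\VC$ requires its centrality in a strong form. This comes for free in the coherent model of the Hecke category, so we use that model instead of the diagrammatic one of \cite{EGait}.

Let $V=\C^n$, $G=GL(V)$ and $\mathfrak g=\mathfrak{gl}(V)$. Let $\Nt$ be the variety of pairs $(x,F_\bullet)$, where $F_\bullet$ is a complete flag and $xF_j\subset F_{j-1}$. The group $\Gm$ rescales $x$ with weight two. Let $Z=\Nt\times_{\mathfrak g}\Nt$ be the derived fiber product.

The bounded derived category $\Coh^{G\times\Gm}(Z)$ is monoidal under convolution \cite{BR,BNP}, which we write as concatenation. Pushforward along the diagonal is monoidal. Let $X_j$ be the pushforward of the line bundle $F_j/F_{j-1}$. The following theorem collects everything that we import.

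\begin{thm}\label{thm:input}
There are invertible objects $T_1,\ldots,T_{n-1}$ of $\Coh^{G\times\Gm}(Z)$ with these properties.
\begin{enumerate}
\item[(a)] \cite{BR} The $T_i$ and $X_j$ satisfy the relations of $\Br_\ext$ up to isomorphism. There are triangles $B_i\to T_i\to\one'$ and $\one''\to T_i^{-1}\to B_i$, where $\one'$ and $\one''$ are shifts of the identity, which lift the quadratic relation.
\item[(b)] \cite[Chapter 7]{CG} The Grothendieck ring of $\Coh^{G\times\Gm}(Z)$ is $\HB_\ext$, matching the elements $T_i$ and $X_j$ with the objects of the same name.
\item[(c)] \cite{Bez}, see also \cite[\S2]{BCHN}. The category $\Coh^G(Z)$ is monoidally equivalent to the Iwahori-equivariant derived category of the affine flag variety of $GL_n$. The object $T_w$ goes to the costandard sheaf $j_{w*}$, and $T_{w^{-1}}^{-1}$ to the standard sheaf $j_{w!}$.
\end{enumerate}
\end{thm}

Let $\HC_\ext$ be the monoidal triangulated subcategory generated by the $T_i^{\pm1}$ and $X_j^{\pm1}$ and their grading shifts. Let $\HC_\fin$ be the one generated by the $T_i^{\pm1}$ alone. Summing over grading shifts forgets the $\Gm$-equivariance, so $\HOM$ can be computed using (c). In particular $\END(T_x)\cong R$, and
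\begin{equation}\label{eq:std}
\HOM(T_x,T_y)=0\text{ unless }y\le x,\qquad
\HOM(T_{x^{-1}}^{-1},T_y)\cong\begin{cases}R&x=y,\\0&x\ne y.\end{cases}
\end{equation}

\subsection{The Wakimoto filtration}

The standard central sheaf is $\VC=V\ot\one$, see \cite{AB}. The flag $F_\bullet$ gives its Wakimoto filtration, with subobject $X_1$ and further subquotients $X_2,\ldots,X_n$. (Our $T_i$ correspond to the inverses of the Rouquier complexes $F_i$ of \cite{EGait}.) We need one fact about Wakimoto sheaves.

\begin{lemma}\label{lem:wak}
If $F\in\HC_\fin$ and $\nu\in\Z^n$ has $\nu_1<0$, then $\HOM(F,X^\nu)=0$.
\end{lemma}

\begin{proof}
Choose $\mu$ such that $\mu$ and $\nu+\mu$ are both increasing. Then
\[
\HOM(F,X^\nu)\cong\HOM(FX^\mu,T_{t_{\nu+\mu}}).
\]
Under Theorem \ref{thm:input}(c), $FX^\mu$ is supported on the cells in the double cosets $S_nt_\gamma S_n$, for $\gamma$ in the convex hull of $S_n\mu$. All entries of such a $\gamma$ are at least $\mu_1$. Since $\nu_1+\mu_1<\mu_1$, the cell of $t_{\nu+\mu}$ is outside the support. Hence there are no maps to its costandard sheaf.
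\end{proof}

\section{The cyclotomic Hecke category}\label{sec:construction}

\subsection{Adjoining morphisms}

Fix a reductive group $D$, possibly disconnected, and a representation $U$ of dimension $d$. For Theorem \ref{thm:main} one takes $D=(\C^\times)^d$ and $U=\C^d$, with weights $Q_1,\ldots,Q_d$. Another choice will be used in \S\ref{sec:dpn}. Let $\Bbbk=\Z[v^{\pm1}]\ot[\Rep D]$. We let $\HB_{d,n}$ denote the quotient of $\HB_\ext\ot[\Rep D]$ by
\begin{equation}\label{eq:cyc}
\sum_{j=0}^d(-1)^j[\Lambda^jU^*]X_1^j=0.
\end{equation}
For the torus the left side is $\prod_i(1-Q_i^{-1}X_1)$, so this is the Ariki--Koike algebra.

Let $E=\Hom(V,U)$. Then $Z\times E$ is the fiber product of $\Nt\times E$ with itself over $\mathfrak g\times E$, so $\Coh^{G\times\Gm\times D}(Z\times E)$ is again monoidal under convolution. Pullback along $Z\times E\to Z$ is monoidal by flat base change, and we suppress it from the notation.

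\begin{notation}
A \emph{twist} of an object is its tensor product with a representation of $\Gm\times D$. We write $\langle\cdots\rangle$ for the smallest strictly full triangulated subcategory which contains the listed objects and their twists. We do not add direct summands. From now on
\[
\HOM(A,B)=\bigoplus_{k,\rho}\Hom(A\ot\rho,B[k])\ot\rho,
\]
where $\rho$ ranges over the irreducible representations of $\Gm\times D$.
\end{notation}

Let $\AC=\langle\HC_\ext\rangle$ and $\FC=\langle\HC_\fin\rangle$. These categories are monoidal, and they are rigid because they are generated by invertible objects. For $A,B\in\HC_\ext$, the projection formula gives
\begin{equation}\label{eq:framedhom}
\HOM_\AC(A,B)=\bigoplus_{k\ge0}\HOM_{\HC_\ext}\bigl(A,B\ot\Sym^k(V\ot U^*)\bigr).
\end{equation}

Say that an object of $\HC_\ext$ has \emph{degree} $k$ if the scalar matrices in $G$ act on it with weight $k$. Thus $X^\al T_u$ and $T_{t_\al u}$ have degree $|\al|$. Only the term $k=\deg A-\deg B$ contributes to \eqref{eq:framedhom}, so
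\begin{equation}\label{eq:degree}
\HOM_\AC(A,B)=\begin{cases}0&\deg A<\deg B,\\ \HOM_{\HC_\ext}(A,B)&\deg A=\deg B.\end{cases}
\end{equation}

\subsection{The Koszul complex}

The tautological map $\varphi\colon V\to U$ on $E$ is a morphism $\VC\to U\ot\one$ in $\AC$. Its restriction to $X_1$ has a Koszul complex
\begin{equation}\label{eq:K}
K=\bigl(\Lambda^dU^*\ot X_1^d\to\cdots\to U^*\ot X_1\to\one\bigr).
\end{equation}
This resolves the structure sheaf of the locus $\varphi(F_1)=0$ in the diagonal $\Nt\times E$. Being a perfect complex on the diagonal, $K$ commutes with every $X^\al$, and its left and right dual is
\begin{equation}\label{eq:Kdual}
K^\vee\cong\Lambda^dU\ot KX_1^{-d}[-d].
\end{equation}

\begin{defn}
Let $\IC\subset\AC$ be the smallest triangulated two-sided tensor ideal containing $K$. The \emph{cyclotomic Hecke category} is the Verdier quotient $\HC_{d,n}=\AC/\IC$. The functor $\flat_d$ is the composition $\HC_\ext\to\AC\to\HC_{d,n}$.
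\end{defn}

The category $\HC_{d,n}$ is rigid monoidal, and $\flat_d$ is monoidal. The next lemma is the reason for adjoining morphisms out of $\VC$ in particular.

\begin{lemma}\label{lem:key}
If $F\in\FC$ and $\nu_1<0$, then $\HOM_\AC(F,KX^\nu)=0$.
\end{lemma}

\begin{proof}
We may assume that $F\in\HC_\fin$. The locus $\varphi(F_1)=0$ is the vector bundle $\Hom(V/F_1,U)$ over $\Nt$. Hence
\[
\HOM_\AC(F,KX^\nu)=\bigoplus_{k\ge0}\HOM_{\HC_\ext}\bigl(F,\Sym^k((\VC/X_1)\ot U^*)X^\nu\bigr),
\]
where the symmetric powers are formed on the diagonal. The Wakimoto filtration of $\VC/X_1$ involves only $X_2,\ldots,X_n$. So each symmetric power is filtered by twists of objects $X^\gamma$ with $\gamma_1=0$. Now apply Lemma \ref{lem:wak} to $X^{\gamma+\nu}$.
\end{proof}

\subsection{The cases $n=1$ and $d=1$}

The reader may find it useful to see what the general results will say in two extreme cases.

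When $n=1$, killing $K$ removes the origin from $E=U$, and the quotient by $G=\Gm$ is $\mathbb P^{d-1}$. So $\HC_{d,1}$ is the equivariant derived category of $\mathbb P^{d-1}$, with an extra polynomial variable. The object $X_1$ is $\mathcal O(-1)$. The window is generated by Beilinson's collection $\mathcal O,\ldots,\mathcal O(1-d)$, and $\Pi=X_1^d$ is the canonical bundle up to twist. The rank is $d$, as desired.

When $d=1$ and $D$ is trivial, $K$ is the cone of a morphism $X_1\to\one$. So $X_1\cong\one$ in the quotient, and $X_j$ becomes the Jucys--Murphy complex $T_{j-1}\cdots T_1T_1\cdots T_{j-1}$. Moreover $\varphi$ splits off the first step of the Wakimoto filtration. For $n=2$ we get $\flat_1(\VC)\cong\one\oplus T_1^2$. Up to the choice of which end of the filtration to trivialize, this agrees with the flattening computed in \cite[Appendix A]{EGait}.

\section{Straightening}\label{sec:straight}

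\subsection{Bernstein relations}

\begin{notation}
Write $A\equiv B$ modulo $\DC$ if $A$ and $B$ are joined by a finite chain of homological shifts, twists by characters, and morphisms in either direction whose cones lie in $\DC$. For $\al\in\Z^n$, let $(\al,s_i\al)$ be the set of lattice points strictly between $\al$ and $s_i\al$.
\end{notation}

Theorem \ref{thm:input}(a) gives
\begin{equation}\label{eq:quad}
T_i\equiv T_i^{-1}\quad\text{modulo }\langle\one\rangle.
\end{equation}
It follows that $\FC=\langle T_u\mid u\in S_n\rangle$.

\begin{lemma}\label{lem:bern}
If $\al_i=\al_{i+1}$ then $T_iX^\al\cong X^\al T_i$. If $\al_i>\al_{i+1}$ then
\[
T_iX^\al T_i\equiv X^{s_i\al}\quad\text{modulo }\langle X^\be,\ X^\be T_i\mid\be\in(\al,s_i\al)\rangle .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:braid}, $T_i$ commutes with $X_iX_{i+1}$ and with $X_j$ for $j\ne i,i+1$. This proves the first statement, and reduces the second to $X^\al=X_i^a$ with $a\ge1$. The case $a=1$ is \eqref{eq:braid}. For $a>1$, \eqref{eq:quad} gives
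\[
T_iX_i^aT_i\cong X_{i+1}T_i^{-1}X_i^{a-1}T_i\equiv X_{i+1}\,T_iX_i^{a-1}T_i\quad\text{modulo }\langle X_{i+1}X_i^{a-1}T_i\rangle,
\]
and we finish by induction on $a$.
\end{proof}

\begin{defn}
A subset $\Om\subset\Z^n$ is \emph{saturated} if it is stable under $S_n$ and contains $(\al,s_i\al)$ whenever it contains $\al$. For such a set let
\[
\PC(\Om)=\langle X^\al T_u\mid\al\in\Om,\ u\in S_n\rangle.
\]
We abbreviate $\PC_{\ge m}=\PC([m,\infty)^n)$ and $\PC_{\le b}=\PC((-\infty,b]^n)$. The \emph{window} is $\WC=\PC([0,d-1]^n)$.
\end{defn}

\begin{lemma}\label{lem:stable}
The category $\PC(\Om)$ is stable under multiplication by $\FC$ on either side. Moreover $\AC=\langle X^\al T_u\rangle=\langle T_uX^\al\rangle$, where $\al\in\Z^n$ and $u\in S_n$.
\end{lemma}

\begin{proof}
Stability on the right is clear. For the left, let $\al\in\Om$ and $F\in\FC$. By \eqref{eq:quad}, if one of $T_i^{\pm1}X^\al F$ lies in $\PC(\Om)$ then both do. When $\al_i\ge\al_{i+1}$, Lemma \ref{lem:bern} shows that $T_iX^\al F$ does. When $\al_i<\al_{i+1}$, apply Lemma \ref{lem:bern} to $s_i\al$. It gives $T_i^{-1}X^\al F\equiv X^{s_i\al}T_iF$ modulo objects $T_i^{-1}X^\be F'$ with $\be\in(\al,s_i\al)$ and $F'\in\FC$. These lie in $\PC(\Om)$ by induction on $|\al_i-\al_{i+1}|$.

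Thus $\PC(\Z^n)$ is stable under left multiplication by all generators, so it is $\AC$. Taking duals gives the other description.
\end{proof}

\subsection{Using the cyclotomic relation}

For $k\in\Z$ let
\begin{equation}
\IC_k=\langle T_uKX^\be T_{u'}\mid u,u'\in S_n,\ \be_1=k\rangle.
\end{equation}
Each $\IC_k$ is stable under $\FC$ on either side. By Lemma \ref{lem:stable}, and because $K$ commutes with each $X^\al$, the ideal $\IC$ is $\langle\IC_k\mid k\in\Z\rangle$.

\begin{lemma}\label{lem:reduce}
Let $\Om$ be finite and saturated, let $m\in\Z$, and let $\Om'\subset\Om$ consist of the elements with no entry equal to $m$.
\begin{enumerate}
\item[(a)] Suppose that $\Om\subset[m,\infty)^n$, and that $\al+j\ep_1\in\Om$ whenever $\al\in\Om$, $\al_1=m$ and $1\le j\le d$. Then $\PC(\Om)\subset\langle\PC(\Om'),\IC_m\rangle$.
\item[(b)] Suppose that $\Om\subset(-\infty,m]^n$, and that $\al-j\ep_1\in\Om$ whenever $\al\in\Om$, $\al_1=m$ and $1\le j\le d$. Then $\PC(\Om)\subset\langle\PC(\Om'),\IC_{m-d}\rangle$.
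\end{enumerate}
\end{lemma}

\begin{proof}
We prove (a). The set $\Om'$ is saturated, so $\DC=\langle\PC(\Om'),\IC_m\rangle$ is stable under $\FC$ on either side. It suffices to show that $X^\al\in\DC$ for $\al\in\Om$. Let $b$ be an upper bound for all entries of elements of $\Om$, and induct on $N(\al)=\sum_i(b-\al_i)^2$.

The function $N$ is symmetric and strictly convex. So Lemma \ref{lem:bern} and the inductive hypothesis show that $X^\al\in\DC$ if and only if $X^{s_i\al}\in\DC$. If $\al\in\Om'$ there is nothing to prove. Otherwise we may permute the entries and assume that $\al_1=m$. Then $KX^\al\in\IC_m$. By \eqref{eq:K} it is an iterated cone of $X^\al$ and of twists of $X^{\al+j\ep_1}$ for $1\le j\le d$. The latter have smaller $N$, so $X^\al\in\DC$.

For (b), take $b$ to be a lower bound and use $KX^{\al-d\ep_1}$. Its leftmost term is the twist of $X^\al$ by the character $\Lambda^dU^*$.
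\end{proof}

\begin{cor}\label{cor:generate}
One has $\AC=\langle\WC,\IC\rangle$. The algebra $\HB_{d,n}$ is spanned over $\Bbbk$ by the $X^\al T_u$ with $\al\in[0,d-1]^n$.
\end{cor}

\begin{proof}
Every object lies in $\PC([a,b]^n)$ for some $a\le0$ and $b\ge d-1$. Use part (a) to raise $a$ to $0$, and then part (b) to lower $b$ to $d-1$. The same induction in the algebra, with \eqref{eq:cyc} in place of $K$, proves the second statement, which is due to \cite{AK}.
\end{proof}

\section{The window}\label{sec:window}

\subsection{Orthogonality}

\begin{lemma}\label{lem:orth}
In $\AC$ one has:
\begin{enumerate}
\item[(a)] $\HOM(\PC_{\ge m},\IC_k)=0$ if $k<m$;
\item[(b)] $\HOM(\IC_k,\PC_{\le b})=0$ if $k+d>b$.
\end{enumerate}
\end{lemma}

\begin{proof}
The objects $T_u$ are invertible, and $\PC_{\ge m}$ and $\PC_{\le b}$ are stable under $\FC$ on either side. So it is enough to test the generators $KX^\be$ of $\IC_k$, with $\be_1=k$, against objects $X^\al T_u$. For (a),
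\[
\HOM(X^\al T_u,KX^\be)\cong\HOM(T_u,KX^{\be-\al}),
\]
and $\be_1-\al_1\le k-m<0$. For (b), \eqref{eq:Kdual} gives
\[
\HOM(KX^\be,X^\al T_u)\cong\HOM(T_u^{-1},KX^{\al-\be-d\ep_1})
\]
up to shift and twist, and $\al_1-\be_1-d\le b-k-d<0$. Both spaces vanish by Lemma \ref{lem:key}.
\end{proof}

\subsection{Morphisms in the quotient}

\begin{prop}\label{prop:ff}
If $A\in\PC_{\ge m}$ and $B\in\PC_{\le m+d-1}$, then the map
\[
\HOM_\AC(A,B)\to\HOM_{\HC_{d,n}}(A,B)
\]
is an isomorphism.
\end{prop}

\begin{proof}
The hypotheses are stable under shifts and twists, so it suffices to treat $\Hom$.

Applying Lemma \ref{lem:reduce}(a) to $[k,b]^n$ for large $b$, we see that $\PC_{\ge k}\subset\langle\PC_{\ge k+1},\IC_k\rangle$. By Lemma \ref{lem:orth}(a) there are no morphisms from $\PC_{\ge k+1}$ to $\IC_k$. Hence every object $C$ of $\langle\PC_{\ge k+1},\IC_k\rangle$ fits in a triangle $P\to C\to I$ with $P\in\PC_{\ge k+1}$ and $I\in\IC_k$. Starting from $A_m=A$, we obtain triangles
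\[
A_{k+1}\to A_k\to I_k,\qquad A_k\in\PC_{\ge k},\quad I_k\in\IC_k\qquad(k\ge m).
\]
This tower has two properties.
\begin{enumerate}
\item[(i)] The map $\Hom_\AC(A,B)\to\Hom_\AC(A_k,B)$ is bijective for all $k\ge m$. This follows from Lemma \ref{lem:orth}(b), since $k+d>m+d-1$.
\item[(ii)] For each $I\in\IC$, one has $\Hom_\AC(A_k,I)=0$ for large $k$. This follows from Lemma \ref{lem:orth}(a), since $I$ is built from finitely many of the $\IC_j$.
\end{enumerate}

A morphism $A\to B$ in the quotient is a roof $A\leftarrow A'\to B$ whose left leg has cone in $\IC$. By (ii), $A_k\to A$ factors through $A'$ for large $k$. So the roof is equivalent to one with apex $A_k$, and by (i) it comes from $\Hom_\AC(A,B)$.

If $f\in\Hom_\AC(A,B)$ vanishes in the quotient, then it factors through an object of $\IC$. By (ii) its restriction to some $A_k$ is zero, and by (i) so is $f$.
\end{proof}

\begin{thm}\label{thm:window}
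The quotient functor restricts to an equivalence $\WC\to\HC_{d,n}$.
\end{thm}

\begin{proof}
It is fully faithful by Proposition \ref{prop:ff} with $m=0$. Its essential image is therefore a triangulated subcategory, which is everything by Corollary \ref{cor:generate}.
\end{proof}

Together with \eqref{eq:framedhom} and Theorem \ref{thm:input}(c), this shows that morphism spaces in $\HC_{d,n}$ are finite-dimensional.

\subsection{The Grothendieck ring}

\begin{thm}\label{thm:K0}
For any $D$ and $U$, the Grothendieck ring of $\HC_{d,n}$ is $\HB_{d,n}$. It is free over $\Bbbk$ on the $X^\al T_u$ with $\al\in[0,d-1]^n$ and $u\in S_n$.
\end{thm}

\begin{proof}
These classes span the Grothendieck group of $\WC$. By homotopy invariance and Theorem \ref{thm:input}(b), the Grothendieck group of $\Coh^{G\times\Gm\times D}(Z\times E)$ is $\HB_\ext\ot[\Rep D]$, where their images are independent. So they form a basis for $\WC$, and hence for $\HC_{d,n}$ by Theorem \ref{thm:window}.

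Theorem \ref{thm:input}(a) and the vanishing of $K$ give a ring homomorphism from $\HB_{d,n}$ to the Grothendieck ring. It sends the spanning set of Corollary \ref{cor:generate} to this basis, so it is an isomorphism.
\end{proof}

This proves Theorem \ref{thm:main}(1). Part (3) follows from Theorem \ref{thm:window} and \eqref{eq:degree}, since $\FC\subset\WC$, with equality when $d=1$.

\section{Standard objects and duality}\label{sec:standard}

\subsection{Standard objects}

\begin{lemma}\label{lem:std}
If $\Om$ is saturated, then $\PC(\Om)=\langle T_w\mid w=t_\al u,\ \al\in\Om,\ u\in S_n\rangle$.
\end{lemma}

\begin{proof}
Call the right side $\DC$. Its indexing set is a union of double cosets for $S_n$, each containing some $t_\al$ with $\al$ increasing. Every $T_w$ in this double coset is obtained from $X^\al$ by multiplying on the left and right by various $T_i^{\pm1}$. So $\DC\subset\PC(\Om)$ by Lemma \ref{lem:stable}.

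Conversely, one of $T_i^{\pm1}T_w$ is $T_{s_iw}$, and the other is congruent to it modulo $\langle T_w\rangle$. The same holds on the right, so $\DC$ is stable under $\FC$ on either side. It contains $X^\al$ for increasing $\al\in\Om$. By Lemma \ref{lem:bern} and induction on $\sum\al_i^2$, it contains $X^\al$ for every $\al\in\Om$.
\end{proof}

Thus the $T_w$ with $w\in\Lambda_d$ generate $\HC_{d,n}$. Set $y\preceq x$ if $\deg T_y<\deg T_x$, or if the degrees agree and $y\le x$ in the Bruhat order. Then Theorem \ref{thm:main}(2) follows from Theorem \ref{thm:window}, \eqref{eq:degree} and \eqref{eq:std}.

\subsection{The trace and the full twist}\label{ssec:duality}

The identity is the least element for $\preceq$, so $\HOM(\one,T_w)=0$ for $e\ne w\in\Lambda_d$. Together with \eqref{eq:degree}, this gives
\begin{equation}
\HOM_{\HC_{d,n}}(\one,X^\al T_u)\cong\begin{cases}R&\al=0\text{ and }u=e,\\0&\text{otherwise}\end{cases}
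\qquad(\al\in[0,d-1]^n).
\end{equation}
The canonical trace on $\HB_{d,n}$ takes the values $1$ and $0$ in exactly these cases \cite{BrMa,MM}. It remains to prove the half of Theorem \ref{thm:main}(4) which concerns $\Pi$.

\begin{prop}\label{prop:Pi}
In $\HC_{d,n}$ one has $\HOM(T_w,\Pi)=0$ for $e\ne w\in\Lambda_d$, and $\HOM(\one,\Pi)$ is free of rank one over $R=\END(\one)$.
\end{prop}

\begin{proof}
Let $\Om$ be the set of $\al\in[0,d]^n$ having at least one entry strictly between $0$ and $d$. It is saturated, and satisfies the hypothesis of Lemma \ref{lem:reduce}(a) with $m=0$. The elements of $\Om'$ have positive entries with sum less than $nd=\deg\Pi$. So Proposition \ref{prop:ff} with $m=1$, together with \eqref{eq:degree}, shows that $\HOM(\PC(\Om'),\Pi)=0$ in $\HC_{d,n}$. Setting $\DC=\langle\PC(\Om),\IC\rangle$, we conclude that
\begin{equation}\label{eq:DPi}
\HOM_{\HC_{d,n}}(\DC,\Pi)=0.
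\end{equation}
By Lemma \ref{lem:std}, this handles every $w\in\Lambda_d$ outside $S_n$.

For $0\le k\le n$, let $\be^k$ consist of $k$ entries $0$ followed by $n-k$ entries $d$. Let $k\ge1$. The inner terms of $KX^{\be^k}$ lie in $\PC(\Om)$, so $X^{\be^k}\equiv X^{\be^k+d\ep_1}$ modulo $\DC$. Use Lemma \ref{lem:bern} to move the new entry $d$ from position $1$ to position $k$. The error terms lie in $\PC(\Om)$, and $\DC$ is stable under $\FC$, so
\[
X^{\be^{k-1}}\equiv(T_{k-1}\cdots T_1)\,X^{\be^k}\,(T_1\cdots T_{k-1})\quad\text{modulo }\DC.
\]
Now $X^{\be^0}=\Pi$ and $X^{\be^n}=\one$, while $T_1(T_2T_1)\cdots(T_{n-1}\cdots T_1)=T_{w_0}$. Therefore $\Pi\equiv T_{w_0}^2$ modulo $\DC$.

For $u\in S_n$ it follows that $T_u\equiv T_uT_{w_0}^{-2}\Pi$. By \eqref{eq:DPi}, up to shift and twist,
\[
\HOM(T_u,\Pi)\cong\HOM(T_uT_{w_0}^{-2}\Pi,\Pi)\cong\HOM(T_uT_{w_0}^{-1},T_{w_0})=\HOM(T_{w_0u^{-1}}^{-1},T_{w_0}).
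\]
The last space may be computed in $\HC_\fin$. By \eqref{eq:std} it is zero for $u\ne e$, and free of rank one for $u=e$. All of these isomorphisms commute with the action of $R$ by tensoring on the left.
\end{proof}

This finishes the proof of Theorem \ref{thm:main}. For the next statement, use the dg enhancement of $\HC_{d,n}$. Write $\underline{\HOM}$ for morphism complexes, and $\underline R$ for the dg endomorphism algebra of $\one$.

\begin{cor}[Serre duality]
For all $A,B\in\HC_{d,n}$, up to a fixed shift and twist,
\[
\underline{\HOM}(B,\Pi A)\simeq\operatorname{RHom}_{\underline R}\bigl(\underline{\HOM}(A,B),\underline R\bigr).
\]
\end{cor}

\begin{proof}
By rigidity we may assume that $A=\one$. Composition gives a map
\[
\underline{\HOM}(B,\Pi)\to\operatorname{RHom}_{\underline R}\bigl(\underline{\HOM}(\one,B),\underline{\HOM}(\one,\Pi)\bigr),
\]
which is exact in $B$. It is a quasi-isomorphism for $B=\one$, and both sides vanish for the other generators $T_w$. Finally, $\underline{\HOM}(\one,\Pi)$ is free of rank one.
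\end{proof}

\section{The groups $G(d,p,n)$}\label{sec:dpn}

Let $d=pr$, let $\zeta$ be a primitive $p$-th root of unity, and set
\[
\mathbb O=\Z[\zeta,1/p][v^{\pm1},Q_1^{\pm1},\ldots,Q_r^{\pm1}].
\]
Consider the Ariki--Koike algebra over $\mathbb O$ with relation $\prod_{i=1}^r(X_1^p-Q_i^p)=0$. The Hecke algebra $\HB_{d,p,n}$ of $G(d,p,n)$ is the subalgebra spanned by the basis elements $X^\al T_u$ with $p$ dividing $|\al|$, see \cite{Ariki}. (When $n=2$ and $p$ is even, the fully generic algebra has a further parameter, which we do not treat.)

Let $\Gamma\subset GL_p$ be generated by $c=\operatorname{diag}(1,\zeta,\ldots,\zeta^{p-1})$ and a cyclic permutation matrix $s$. It contains the group $\mu_p$ of scalar $p$-th roots of unity. Apply the construction of \S\ref{sec:construction} with
\[
D=(\C^\times)^r\times\Gamma,\qquad U=\C^r\ot\C^p.
\]
The diagonal copy of $\mu_p$ in $G\times\Gamma$ acts trivially on $Z\times E$. So $\AC$ splits according to the characters of $\mu_p$, compatibly with convolution. The object $K$ lies in the trivial summand, so the splitting descends to the quotient. Let $\HC_{d,p,n}$ be the trivial summand of the quotient. It is a rigid monoidal triangulated category.

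Write $\Bbbk=\bigoplus_{j\in\Z/p\Z}\Bbbk_j$, according to the weight of $\mu_p\subset\Gamma$. Evaluating characters of $\Gamma$ at $c$ gives a ring homomorphism $\Bbbk\to\mathbb O$.

\begin{thm}\label{thm:dpn}
There is an algebra isomorphism $[\HC_{d,p,n}]\ot_{\Bbbk_0}\mathbb O\cong\HB_{d,p,n}$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:K0},
\[
[\HC_{d,p,n}]=\bigoplus_{\al\in[0,d-1]^n,\ u\in S_n}\Bbbk_{-|\al|}\cdot X^\al T_u .
\]
Evaluation at $c$ turns \eqref{eq:cyc} into $\prod_i(1-Q_i^{-p}X_1^p)=0$. So it gives an algebra map from $[\HC_{d,p,n}]\ot_{\Bbbk_0}\mathbb O$ to the Ariki--Koike algebra above. This map sends the summands with $p$ dividing $|\al|$ isomorphically onto $\HB_{d,p,n}$.

The other summands vanish after base change. Indeed, define a character $\chi$ of $\Gamma/\mu_p$ by $sgs^{-1}=\chi(g)g$. Since conjugation by $s$ is inner, any representation of $\Gamma$ on which $\mu_p$ has weight $j$ is isomorphic to its twist by $\chi^j$. Thus $(1-\chi^j)\Bbbk_j=0$. But $\chi(c)$ is a primitive $p$-th root of unity, so $1-\chi(c)^j$ is a unit in $\mathbb O$ whenever $p$ does not divide $j$.
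\end{proof}

\end{document}
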